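\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\Sort}{\operatorname{Sort}}
\renewcommand{\paragraph}[1]{\vspace{.4cm}\noindent\textbf{#1} }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\title{Rotating Histograms Instead of Keys,\\ and How to Build a Deterministic Dictionary in $O(n\log\log n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How quickly can a deterministic algorithm turn $n$ keys of $w$ bits into a linear-space table with constant-time lookups? Since 2008, the best bound valid for all $w$ has been Ru\v{z}i\'c's $O(n(\log\log n)^2)$, which is a factor of $\log\log n$ above the best published bound for deterministic sorting.

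We remove this factor, building such a dictionary in $O(n\log\log n)$ time for every word length. Our main tool is a deterministic relative of Kuszmaul's rotated trie. It rotates small histograms rather than individual keys, which makes it affordable to try every rotation.

The same tool removes the corresponding factor in external memory. With blocks of at least $\log\log n$ words, a linear-space dictionary with $O(1)$-I/O lookups can be built deterministically in $O(\Sort(n))$ I/Os.
\end{abstract}

\section{Introduction}

A \defn{static dictionary} stores a fixed set $S$ of $n$ \defn{keys}, each with an associated value. A lookup of $x$ reports whether $x\in S$ and, if so, returns its value. Keys and values occupy one $w$-bit machine word each. Throughout the paper, a dictionary is required to use $O(n)$ words and to answer every lookup in constant time.

Fredman, Koml\'os, and Szemer\'edi \cite{FKS} showed that every set has such a dictionary, and that a randomized algorithm can build it in linear expected time. Our subject is the time needed to build it \emph{without} randomness.

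\paragraph{Past work on deterministic construction.}
Tarjan and Yao \cite{TY} gave a polynomial-time construction for keys of $O(\log n)$ bits. For general $w$, the original bound of $O(n^3w)$ \cite{FKS} was lowered to $O(n^2w)$ by Raman \cite{Raman}, to $O(n^{2+\epsilon})$ by Andersson \cite{Andersson}, to $O(n^{1+\epsilon})$ by Miltersen \cite{Miltersen}, and to $O(n\log n)$ by Hagerup, Miltersen, and Pagh \cite{HMP}.

In 2008, Ru\v{z}i\'c \cite{RuzicSort} brought the cost down to $O(\log\log n)$ times the cost of sorting, both on the word RAM and in external memory. With Han's $O(n\log\log n)$ sorting algorithm \cite{Han}, this gives $O(n(\log\log n)^2)$ time. The bound improves to $O(n\log\log n)$ for keys of $O(\log n)$ bits, and faster constructions are also known once $w$ is a sufficiently large power of $\log n$ \cite{RuzicSig}. To our knowledge, the general bound has not moved since, and it is still the one used in applications (see, e.g., \cite{KK}). The question left open is whether the extra factor of $\log\log n$ is needed.

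Recent progress on deterministic \emph{dynamic} dictionaries \cite{YZ,HKKL} does not answer this question. Those works show that constant-time lookups force polynomial-time insertions, so one cannot hope to build the table by inserting keys one at a time.

\paragraph{This paper: removing the extra factor.}
We show that, for every word length, a dictionary can be built deterministically in
\[
O(n\log\log n)
\]
time and linear working space (Theorem~\ref{thm:main}). This equals Han's bound, which is the best published bound for deterministic sorting with general $w$. The algorithm sorts only a constant number of times.

Our second result concerns external memory, where we replace Ru\v{z}i\'c's $O(\Sort(n)\log\log n)$ I/Os by $O(\Sort(n))$ I/Os (Theorem~\ref{thm:io}). Here the algorithm knows the block and memory sizes, and we assume that a block holds at least $\log\log n$ words.

We do not obtain linear time. For keys of $O(\log n)$ bits, which can be radix sorted in linear time, our word-RAM bound only matches Ru\v{z}i\'c's. Whether it can be improved remains open.

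\paragraph{Choosing rotations by counting.}
The starting point is Kuszmaul's \defn{rotated trie} \cite{Kuszmaul}, a randomized dynamic dictionary designed to have a tiny failure probability or to use few random bits. We borrow two ideas from it. First, one can balance load by cyclically rotating the arrays of a radix trie and laying them on top of each other. Second, if a node receives an array only when many keys lie beneath it, then those keys can pay for a slow computation of its rotation.

We push the second idea until no randomness is needed. In our \defn{counting rotated trie}, the arrays have a short length $p$ and hold counts rather than pointers. A node receives an array only if at least $wp^3$ keys lie beneath it, and these keys pay for an exhaustive search over rotations. Each key is counted once, at its deepest ancestor with an array. From there up, it moves as part of a histogram. The outcome is a linear-time procedure that divides the number of collisions by nearly $p$. It works for keys of any length up to $w$ and it preserves their sorted order, so it can be repeated without sorting again.

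Several other ingredients have earlier sources. Overlaying shifted rows goes back to Tarjan and Yao \cite{TY}, and choosing hash parameters greedily from collision counts appears in \cite{Raman,HMP}. Working in $O(\log\log n)$ stages is a feature of \cite{RuzicSort}, and our geometrically shrinking output lengths resemble those of Celis, Reingold, Segev, and Wieder \cite{CRSW}. Our treatment of long keys combines the blockwise hashing of signature sort \cite{AHNR} with blind trie search \cite{AFK,FG} and with the idea of retrieving a prefix length from a table \cite{BBPV}.

\paragraph{Outline.}
Section~\ref{sec:prelim} fixes conventions and lists the tools that we cite. Section~\ref{sec:trie} develops the counting rotated trie, and Section~\ref{sec:bins} iterates it to spread the keys over small bins. Section~\ref{sec:long} handles long keys and proves the main theorem. Section~\ref{sec:io} treats external memory.

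\section{Preliminaries and Conventions}\label{sec:prelim}

\paragraph{The machine.}
We use the word RAM with addition, multiplication, shifts, and bitwise operations. Numbers of $O(w)$ bits can be manipulated in constant time. So can the most significant set bit of a word be found, given the usual few constants that depend only on $w$ \cite{FW}. By simulating longer words, we may assume that $w$ is at least a large constant times $\log n$. This ensures that every auxiliary key we create fits in a word.

Logarithms are base $2$, and $[m]=\{0,\dots,m-1\}$. The parameter $n$ stays fixed throughout, and subproblems may have fewer than $n$ keys.

\paragraph{Three standard tools.}
All three of the following are deterministic.

\begin{fact}[P\v{a}tra\c{s}cu and Thorup \cite{PT}]\label{fact:fusion}
A set of $z\le w^{O(1)}$ keys with values can be stored in $O(z)$ time and space so that lookups and predecessor queries take constant time. We call this structure a \defn{fusion node}.
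\end{fact}

\begin{fact}[Han \cite{Han}]\label{fact:sort}
One can sort $n$ words in $O(n\log\log n)$ time and linear space.
\end{fact}

\begin{fact}[{\cite[Theorem 3.3]{RuzicUniform} and \cite[Section 4.2]{HKKL}}]\label{fact:slow}
There is a constant $c\ge1$ such that, given $z\ge2$ distinct keys of $v\le w$ bits, one can construct each of the following in $O(zw^c)$ time and space:
\begin{enumerate}
\item[(a)] a binary fraction $\gamma$ of $v+O(\log z)$ bits such that $y\mapsto\lfloor z^7\operatorname{frac}(\gamma y)\rfloor$ is injective on the keys;
\item[(b)] a dictionary for the keys, with $O(z)$ words and constant lookup time.
\end{enumerate}
\end{fact}

We set $L=w^{c+2}$, so that Fact~\ref{fact:slow} can be applied to $wn/L$ keys in $O(n)$ time. If $n\le w^{24}$, a single fusion node solves our problem. On the word RAM we therefore assume that $n>w^{24}$.

\paragraph{Grouped lists.}
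A \defn{grouped list} is a list of distinct keys that is divided into contiguous \defn{classes}. Each key carries the number of its class, the class numbers increase along the list, and each class is sorted. The \defn{collision count} of the list is
\[
\Phi=\sum_{\text{classes }K}|K|^2,
\]
the number of ordered pairs $(x,x')$ in a common class, including those with $x=x'$.

\paragraph{Heavy nodes and anchors.}
Suppose that the keys have $u\le w$ bits. Given a digit length $\ell$, we write a key as $x=x_1x_2\cdots x_d$, with $d=\lceil u/\ell\rceil\le w$ digits from $[2^\ell]$, most significant first. Each class has its own trie, whose nodes at depth $i$ are the $i$-digit prefixes of its keys.

Given a threshold $\tau\ge2$, a node is \defn{heavy} if at least $\tau$ keys lie beneath it, and \defn{light} otherwise. Ancestors of heavy nodes are heavy, and leaves are light. Each depth has at most $n/\tau$ heavy nodes, so there are at most $dn/\tau$ in all. The \defn{anchor} of a key is its deepest heavy ancestor. Keys in classes of size less than $\tau$ have no anchor.

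\begin{lemma}\label{lem:anchors}
Given a grouped list, one can list the heavy nodes by depth, each with its parent and the sorted list of keys anchored at it. This takes $O(1)$ scans, one stable sort on labels with $d+1$ possible values, and $O(d+dn/\tau)$ further operations. On the word RAM, the total time is $O(n+dn/\tau)$.
\end{lemma}
\begin{proof}
Let $e_j$ be the number of leading digits shared by entries $j$ and $j+\tau-1$. Put $e_j=-1$ if these entries are in different classes or if one of them does not exist. Each $e_j$ is found with one most-significant-bit operation.

The keys beneath a node are consecutive. Hence an ancestor of entry $j$ is heavy exactly when it covers a window of $\tau$ consecutive entries that includes $j$. The anchor of entry $j$ therefore has depth $\max(e_{j-\tau+1},\dots,e_j)$, where $-1$ means that there is no anchor. To compute all these maxima in $O(1)$ scans, cut the sequence into segments of length $\tau$ and take prefix and suffix maxima in each. Every window is the union of at most one suffix and one prefix.

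Every heavy node covers an entry whose position is a multiple of $\tau$. Visit these entries in order. For each one, and each depth up to that of its anchor, create a node for its class and prefix unless this is the last node created at that depth. This produces all heavy nodes and their parents in $O(d+dn/\tau)$ operations.

Finally, stably sort the keys by anchor depth. Within each depth, the keys and the heavy nodes appear in the same order, so a merge assigns each key to its anchor.
\end{proof}

\section{The Counting Rotated Trie}\label{sec:trie}

In this section, we refine a grouped list so that its collision count falls by a factor of nearly $p$. Fix a digit length $\ell$ and a prime $p$ with
\begin{equation}\label{eq:params}
2w\le 2^\ell<p<2^{\ell+1}\qquad\text{and}\qquad wp^3\le n,
\end{equation}
and use the threshold $\tau=wp^3$.

\paragraph{The function to be chosen.}
We will pick multipliers $\alpha_1,\dots,\alpha_d\in[p]$ and split each class according to
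\[
h(x)=Y(x)\bmod p,\qquad\text{where } Y(x)=\sum_{i=1}^d\alpha_ix_i .
\]
By \eqref{eq:params}, any sum of at most $d$ products $\alpha_jx_i$ is less than $w2^{2\ell+1}\le2^{3\ell}$.

The function can be evaluated in constant time by a standard packing argument. For $e\in\{0,1,2\}$, let
\begin{equation}\label{eq:pack}
X_e=\sum_{i\equiv e\ (\mathrm{mod}\ 3)}x_i2^{(d-i)\ell},
\qquad
A_e=\sum_{i\equiv e\ (\mathrm{mod}\ 3)}\alpha_i2^{i\ell}.
\end{equation}
We store $A_e$, and we obtain $X_e$ by masking $x$. In $X_eA_e$, the term $x_i\alpha_j$ begins at bit $(d+j-i)\ell$. These positions differ by multiples of $3\ell$, so no carry passes from one to the next. The $3\ell$ bits beginning at position $d\ell$ thus hold $\sum_{i\equiv e}\alpha_ix_i$, and the three results add up to $Y(x)$. A table of size $2^{3\ell}\le n$ gives the remainder modulo $p$.

\paragraph{Multipliers as rotations.}
Define the tail sums $h_i(x)=\sum_{j\ge i}\alpha_jx_j\bmod p$, with $h_{d+1}=0$. Consider a heavy node $\nu$ at depth $i-1$. For each digit $a$, define the histogram
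\[
H_{\nu,a}[r]=\bigl|\{x\text{ beneath }\nu : x_i=a,\ h_{i+1}(x)=r\}\bigr|,\qquad r\in[p].
\]
Since $h_i(x)\equiv\alpha_ix_i+h_{i+1}(x)$, setting $\alpha_i=\alpha$ rotates the histogram of child $a$ by $\alpha a$ positions. The histogram of $h_i$ beneath $\nu$ is then the overlay
\[
G^\alpha_\nu[r]=\sum_{a\in[2^\ell]}H_{\nu,a}[(r-\alpha a)\bmod p].
\]

\paragraph{Choosing the rotations from the bottom up.}
We apply Lemma~\ref{lem:anchors} and set all multipliers to zero. Then, for $i=d,d-1,\dots,1$, we process the heavy nodes $\nu$ at depth $i-1$, across all classes, as follows.
\begin{enumerate}
\item For each heavy child of $\nu$, reached by digit $a$, copy the overlay saved at that child into $H_{\nu,a}$.
\item The remaining keys beneath $\nu$ are those anchored at $\nu$. For each such key $x$, increment $H_{\nu,x_i}[h_{i+1}(x)]$, starting from zero. As $\alpha_1,\dots,\alpha_i$ are still zero, $h_{i+1}(x)$ is the current value of $h(x)$.
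\item Try every $\alpha\in[p]$, and let $\alpha_i$ be a value minimizing $\sum_\nu\sum_r G_\nu^\alpha[r]^2$. Save $G_\nu^{\alpha_i}$ at each $\nu$, and add $\alpha_i$ to the packed constants in \eqref{eq:pack}.
\end{enumerate}
At the end, we stably sort the entire list by $h(x)$, using counting sort. Keys with the same old class and the same value of $h$ are now contiguous and still in sorted order. They form the new classes.

\paragraph{Bounding the running time.}
Each key takes part in Step 2 at most once, at constant cost. Each heavy node uses $O(p^2)$ words and $O(p^3)$ time, since there are $p$ candidates and each overlay has fewer than $p^2$ terms. The heavy nodes together cost
\[
O\!\left(p^3\cdot\frac{dn}{\tau}\right)=O(n).
\]
Selecting the minima costs another $O(dp)=O(n)$, and the final sort takes $O(n)$ time.

\paragraph{Bounding the collisions.}
Consider an ordered pair $(x,x')$ in an old class, and look at its lowest common ancestor.

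If this ancestor is light, then $x'$ lies beneath the highest light ancestor of $x$. There are fewer than $\tau$ such $x'$ for each $x$, and so at most $n\tau$ such pairs. We allow all of them to collide.

Now let $P_i$ be the set of pairs whose lowest common ancestor is a heavy node at depth $i-1$. Such a pair agrees on the first $i-1$ digits, so it collides under $h$ exactly when
\[
\alpha_i(x_i-x_i')\equiv h_{i+1}(x')-h_{i+1}(x)\pmod p .
\]
The right side is already fixed when $\alpha_i$ is chosen. Since $0<|x_i-x'_i|<p$, exactly one of the $p$ candidates satisfies the congruence. Thus an average candidate makes $|P_i|/p$ of these pairs collide.

The quantity minimized in Step 3 counts the pairs that lie beneath a common $\nu$ and have equal $h_i$. Those pairs that lie beneath a common child contribute the same amount for every $\alpha$, and the others belong to $P_i$. So Step 3 minimizes the number of collisions in $P_i$, and at most $|P_i|/p$ of them occur.

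\paragraph{Assembling the result.}
The sets $P_i$ are disjoint, so $\sum_i|P_i|\le\Phi$. We have proved the following.

\begin{proposition}\label{prop:round}
Suppose that \eqref{eq:params} holds. Given a grouped list with collision count $\Phi$, the counting rotated trie finds $h$ and splits the classes by $h$ in $O(n)$ time and space. The resulting grouped list has collision count at most
\[
\Phi/p+nwp^3 .
\]
\end{proposition}

\section{From One Round to Small Bins}\label{sec:bins}

In this section, we repeat Proposition~\ref{prop:round} until the collision count is at most $nT$, for a target $T\ge w^{24}$. We then evaluate all of the rounds together in constant time. Write
\[
\lambda(T)=\log(2+\log_Tn)=O(\log\log n).
\]

\paragraph{Scheduling the rounds.}
Start with the sorted keys as a single class. We maintain a number $D$ with $\Phi\le nD$, beginning with $D=n$. While $D>T$, we take $\ell=\lfloor(\log D)/8\rfloor$, find a prime $p$ between $2^\ell$ and $2^{\ell+1}$ by sieving, and apply Proposition~\ref{prop:round}.

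Since $D>w^{24}$, we have $2^\ell>D^{1/8}/2\ge2w$ and
\begin{equation}\label{eq:slack}
wp^5\le32\,wD^{5/8}\le D\le n .
\end{equation}
So \eqref{eq:params} holds, and the new collision count is at most $nD/p+nD/p^2$. We therefore replace $D$ by
\[
D'=\frac Dp\left(1+\frac1p\right).
\]
Note that $3\le D'\le4D^{7/8}\le D^{0.9}$, as $w$ is large. Hence the number of rounds is $\rho=O(\lambda(T))$.

Use the subscript $b$ for the parameters of round $b$. The final classes, which we call \defn{bins}, are given by the mixed-radix number
\[
g(x)=\sum_{b=1}^{\rho}\bigl(Y_b(x)\bmod p_b\bigr)\,p_1p_2\cdots p_{b-1}.
\]
If $D_{\mathrm{end}}$ is the final value of $D$, then, because $p_b>w\ge\rho$,
\[
\prod_b p_b=\frac n{D_{\mathrm{end}}}\prod_b\left(1+\frac1{p_b}\right)\le\frac n3\left(1+\frac1w\right)^{w}\le n .
\]
Thus $g$ takes values in $[n]$, and $\sum_b\ell_b\le\log n$.

\paragraph{Evaluating every round at once.}
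Let $o_b=3(\ell_1+\dots+\ell_{b-1})$. Since $Y_b(x)<2^{3\ell_b}$, the number
\[
Z(x)=\sum_b2^{o_b}Y_b(x)
\]
is the concatenation of the $Y_b(x)$. It has at most $3\log n$ bits, and each of its fields has at most $\frac12\log n$ bits. Group the fields greedily into $O(1)$ runs of at most $\frac12\log n$ bits. For each run, a table of size at most $\sqrt n$ gives its contribution to $g(x)$. So it suffices to compute $Z(x)$, and we can do this in two situations.

\emph{Keys with $u=O(\log n)$ bits.} The integer $Z(x)$ is a linear function of the bits of $x$. Cut $x$ into $O(1)$ pieces of at most $\frac12\log n$ bits, tabulate the contribution of each piece, and add the results.

\emph{Keys with $\rho^2(u+\log n)=O(w)$.} Here there is room to perform the products of \eqref{eq:pack} side by side. Let $q=u+\lceil\log n\rceil$, which is at least every $d_b\ell_b$. View numbers as divided into lanes of $V$ bits, where $V$ is a large constant multiple of $q$. Fix $e\in\{0,1,2\}$. One multiplication copies $x$ into lanes $1,\dots,\rho$, and one mask then gives $\sum_bX_{b,e}2^{bV}$. Multiply this by the stored constant
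\[
\sum_bA_{b,e}\,2^{\,q-d_b\ell_b+o_b}\,2^{b\rho V}.
\]
The shifted product of $X_{b',e}$ and $A_{b,e}$ lies within lane $b'+b\rho$, and different pairs $(b',b)$ use different lanes. In particular, the $e$-th partial sum of $Y_b(x)$ lies in lane $b(\rho+1)$, in the $3\ell_b$ bits beginning at offset $q+o_b$.

Mask away everything else, and multiply by $\sum_{j<\rho}2^{j(\rho+1)V}$. This collects the $\rho$ fields in lane $\rho(\rho+1)$. There are no carries, because different fields have disjoint ranges of offsets. Extracting this lane, dropping its $q$ low bits, and adding over the three values of $e$ gives $Z(x)$. Every number involved has $O(\rho^2V)=O(w)$ bits.

In both situations, the tables and constants take $O(n)$ time to prepare.

\paragraph{Moving overfull bins to a backyard.}
Since the collision count is at most $nT$, at most $n/L$ keys lie in bins of size greater than $TL$. We remove those keys and store them in a separate \defn{backyard} dictionary, which every lookup checks first. By Fact~\ref{fact:slow}(b), building it takes $O(n)$ time. Altogether, we obtain the following.

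\begin{proposition}\label{prop:bins}
Let $T\ge w^{24}$, and suppose that $u=O(\log n)$ or that $\lambda(T)^2(u+\log n)=O(w)$. Given at most $n$ sorted $u$-bit keys, one can build a backyard dictionary and a constant-time function $g$ with range $[n]$, in $O(n\lambda(T))$ time and $O(n)$ space. The keys outside the backyard are returned as a grouped list whose classes are given by $g$ and have size at most $TL$.
\end{proposition}

With $T=w^{24}$, every bin fits in a fusion node. This recovers Ru\v{z}i\'c's bound for polynomial universes \cite{RuzicSort}, which will be our base case.

\begin{corollary}\label{cor:short}
A dictionary for at most $n$ keys of $O(\log n)$ bits can be built deterministically in $O(n\log\log n)$ time and $O(n)$ space.
\end{corollary}

\section{Handling Long Keys}\label{sec:long}

For keys that fill a word, the rounds of Section~\ref{sec:bins} can still be \emph{constructed} quickly, but there is no room to \emph{evaluate} them in parallel. In this section, we make room by replacing each key with two shorter ones. The result is our main theorem.

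\begin{theorem}\label{thm:main}
For every word length $w\ge\log n$, a dictionary for $n$ keys of $w$ bits, with $O(n)$ words of space and worst-case constant lookup time, can be built deterministically in $O(n\log\log n)$ time and $O(n)$ working space.
\end{theorem}

\subsection{Reduction to Two Shorter Keys}

\begin{lemma}\label{lem:split}
Consider a grouped list whose classes have size at most $s$, where $s\ge2$, and are given by a constant-time function $g$ with range $[n]$. Suppose that each key consists of $m\le w$ digits of $v\le w$ bits, where $mv=O(w)$ and
\[
m\log s=O(v).
\]
Then a dictionary for the keys can be built in $O(n)$ time and space, plus one sort and two dictionary constructions, each on at most $n$ keys of $O(v+\log n)$ bits.
\end{lemma}

The plan is for the first of the two dictionaries to lead us to the anchor of the query, and for the second to take one more step down the trie.

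We apply Lemma~\ref{lem:anchors} with $v$-bit digits and threshold $\tau=L$. Each heavy node stores an identifier in $[n]$, its depth, its prefix, and an array of its ancestors. This takes $O(n+m^2n/L)=O(n)$ time and space. Each class with fewer than $L$ keys is stored in a fusion node, and an array indexed by $g$ points to the data for each class. From now on we consider the classes with at least $L$ keys.

\paragraph{Hashing only the heavy edges.}
For such a class $K$, let $E_K$ be the set of digits that label edges into heavy nodes. Its size $z$ is at most $m|K|/L\le s$. By Fact~\ref{fact:slow}(a), in $O(|K|)$ time we find a function
\[
f_K(y)=\lfloor z^7\operatorname{frac}(\gamma y)\rfloor
\]
that is injective on $E_K$. (If $z<2$, we take $f_K=0$.) Its values fit in $t=\lceil7\log s\rceil$ bits. The \defn{signature} $\sigma(x)$ of a key $x$ in class $K$ lists $f_K(x_1),\dots,f_K(x_m)$ in a fixed order. It has $mt=O(v)$ bits.

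Signatures can be computed in constant time, as in \cite{AHNR}. Write $\gamma=A/2^q$, where $q=O(v)$ and $A<2^q$. Then $f_K(y)=\lfloor(Ay\bmod2^q)\,z^7/2^q\rfloor$. Choose a constant $\kappa$ such that $V=\kappa v$ is at least $mt$ and at least the length of both products in this formula.

For each residue modulo $\kappa$, mask out the digits whose positions have that residue. This leaves $m'=\lceil m/\kappa\rceil$ or fewer digits, spaced $V$ bits apart. Two multiplications and a few masks and shifts apply $f_K$ to all of them. To make the results contiguous, multiply by $\sum_{j<m'}2^{j(V-t)}$. Copy $j$ of result $i$ then begins at bit $(i+j)V-jt$. Since $m't\le V$, no two copies overlap, and those with $i+j=m'-1$ are adjacent. Concatenating the $\kappa$ strings obtained in this way gives $\sigma(x)$. The required masks take $O(w)=O(|K|)$ time to prepare.

\paragraph{Recovering the anchor from a signature.}
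We have not tested $f_K$ on digits outside $E_K$, so many keys may share a signature. The next lemma shows that this does no harm.

\begin{lemma}\label{lem:blind}
Let $x,x'\in K$ have the same signature, and let $\nu$ and $\nu'$ be their anchors. If $\nu'$ is at least as deep as $\nu$, then $\nu$ is the longest common prefix, in whole digits, of $x$ and $\nu'$.
\end{lemma}
\begin{proof}
Let $i$ be the depth of $\nu$. For $j\le i$, both $x_j$ and $x_j'$ label edges into heavy nodes, so both belong to $E_K$. They have the same image under $f_K$, and hence they are equal. Thus $\nu$ is a prefix of $\nu'$. A longer common prefix of $x$ and $\nu'$ would be a heavy ancestor of $x$ that is deeper than $\nu$, which is impossible.
\end{proof}

\paragraph{The two dictionaries.}
We sort the keys by $(g(x),\sigma(x))$. The first dictionary maps each pair that occurs to a deepest anchor among the keys with that pair.

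The second dictionary has one entry for each nonempty light child of a heavy node. Its key is the identifier of the heavy node together with the digit leading to the child. Its value points to a fusion node for the fewer than $L$ keys beneath the child. These sets are disjoint, and they are consecutive runs in the lists from Lemma~\ref{lem:anchors}, so all the fusion nodes take $O(n)$ time to build. Both dictionaries have at most $n$ keys, of $O(v+\log n)$ bits each.

\paragraph{Performing a lookup.}
Given $x$, compute $g(x)$. If the class is small, search its fusion node. Otherwise, look up $(g(x),\sigma(x))$ in the first dictionary to get a node $\nu'$. Compute the number $i$ of leading digits shared by $x$ and $\nu'$, and read the depth-$i$ ancestor $\nu$ of $\nu'$. Look up $(\nu,x_{i+1})$ in the second dictionary, and search for $x$ in the fusion node that it returns. If any search fails, report that $x$ is absent.

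If $x$ is stored, then $\nu$ is its anchor by Lemma~\ref{lem:blind}, so the lookup reaches the fusion node containing $x$. If $x$ is not stored, then it is never reported present, because the fusion nodes hold complete keys. This proves Lemma~\ref{lem:split}.

\subsection{Proof of Theorem~\ref{thm:main}}

We use Lemma~\ref{lem:split} twice. The first use creates the room needed by Proposition~\ref{prop:bins}. That proposition in turn creates bins small enough for the second use to produce keys of $O(\log n)$ bits.

\paragraph{From long keys to medium keys.}
Sort the input, and regard it as a single class. Take $s=n$, $v=\lceil\sqrt{w\log n}\,\rceil$, and $m=\lceil w/v\rceil$. Then $m\log s=O(v)$, so Lemma~\ref{lem:split} leaves two dictionary problems on keys of
\[
u=O\bigl(\sqrt{w\log n}\bigr)
\]
bits. We solve each of them as follows.

\paragraph{From medium keys to small bins.}
Sort the keys. Let $R=w/\log n$, and now take
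\[
v=\lceil\log n\rceil,\qquad m=\lceil u/v\rceil=O(\sqrt R),\qquad T=\max\bigl\{w^{24},\,2^{\lceil(\log n)/m\rceil}\bigr\}.
\]
Since $\log_Tn\le m$, we have $\lambda(T)=O(\log(2R))$. Therefore
\[
\lambda(T)^2(u+\log n)=O\!\left(w\cdot\frac{\log^2(2R)}{\sqrt R}\right)=O(w).
\]
So Proposition~\ref{prop:bins} applies. In $O(n\log\log n)$ time, it produces a backyard and bins of size at most $s=TL$.

\paragraph{From small bins to short keys.}
If $T=w^{24}$, we store each bin in a fusion node and are done. Otherwise $T>w^{24}$, so $L=T^{O(1)}$ and $\log s=O(\log T)=O((\log n)/m)$. Thus $m\log s=O(v)$. Lemma~\ref{lem:split} now leaves two dictionary problems on keys of $O(\log n)$ bits, and Corollary~\ref{cor:short} solves them.

\paragraph{Adding up the costs.}
In total there are two problems on medium keys and at most four on short keys. The construction therefore performs $O(1)$ sorts, applies Proposition~\ref{prop:bins} $O(1)$ times, and does $O(n)$ other work. By Fact~\ref{fact:sort}, this takes $O(n\log\log n)$ time and $O(n)$ space. A lookup visits $O(1)$ components and spends constant time in each. This proves Theorem~\ref{thm:main}.

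\section{Achieving the Sorting Bound in External Memory}\label{sec:io}

In the external-memory model \cite{AV}, one I/O moves a block of $B\le n$ words between the disk and a memory of $M$ words. We take $M$ to be at least a large constant times $B$. Computation in memory is free, and $n$ words can be sorted in $O(\Sort(n))$ I/Os, where
\[
\Sort(n)=\frac nB\max\left\{1,\ \log_{M/B}\frac nB\right\}.
\]

\begin{theorem}\label{thm:io}
Suppose that $B\ge\log\log n$. For every $w\ge\log n$, a dictionary for $n$ keys of $w$ bits, with $O(n/B)$ blocks and $O(1)$ I/Os per lookup, can be built deterministically in $O(\Sort(n))$ I/Os.
\end{theorem}

The reason is that round $b$ rearranges the keys only by labels of $O(\ell_b)$ bits, and these lengths sum to $O(\log n)$. All the rounds together therefore cost about as much as one radix sort.

\paragraph{Adjusting the parameters.}
Let $W=\max\{w,B\}$. Sort the input, and run the rounds of Section~\ref{sec:bins} with target $T=MW^{24}$ and with the larger threshold $\tau=Bwp^3$. The additive term in Proposition~\ref{prop:round} becomes $nBwp^3$. Since $D>W^{24}$, inequality \eqref{eq:slack} strengthens to
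\[
Bwp^5\le32\,W^2D^{5/8}\le D\le n,
\]
so the recurrence for $D$ is unchanged. If $n\le T$, there are no rounds. Otherwise $n>M$ and $n>B^2$, and the number of rounds is $\rho=O(\log(2+\log_Mn))$.

\paragraph{The cost of the rounds.}
Radix sort with fan-out $\Theta(M/B)$ stably sorts $N$ records by $t$-bit labels in
\[
O\!\left(\left(1+\frac NB\right)\left(1+\frac t{\log(M/B)}\right)\right)
\]
I/Os, where inputs that fit in memory are sorted there.

A round now has at most $n/(Bp^3)$ heavy nodes. All the work on these nodes and their histograms thus amounts to $O(n/B)$ word operations, and we can afford one I/O for each operation.

The remaining work consists of scans and three kinds of sorts. Lemma~\ref{lem:anchors} sorts by anchor depth, a label of $O(\log w)=O(\ell)$ bits. To perform Step 2 at a node, we sort the keys anchored there by the $O(\ell)$-bit label $(x_i,h_{i+1}(x))$ and count equal labels. The last step of the round sorts by $h(x)$. The additive overheads of the per-node sorts total $O(\ell n/(Bp^3))=O(n/B)$. Hence all the rounds together cost
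\[
\sum_{b=1}^\rho O\!\left(\frac nB\left(1+\frac{\ell_b}{\log(M/B)}\right)\right)
=O\!\left(\frac nB\left(\rho+\frac{\log n}{\log(M/B)}\right)\right)
=O(\Sort(n)).
\]
The last step uses $\rho=O(\log_Mn)$ and $\log n\le2\log(n/B)$.

\paragraph{Storing the bins.}
At most $n/(LB)$ keys lie in bins of size greater than $TLB$. We store them in a backyard using Fact~\ref{fact:slow}(b), which takes $O(n/B)$ word operations and hence $O(n/B)$ I/Os.

Every other bin has at most $MW^{O(1)}$ keys. Cut it into consecutive pieces of $\Theta(M)$ keys, with the last piece possibly smaller. For each piece, build a dictionary in memory by Theorem~\ref{thm:main}, and write these dictionaries to disk one after another.

A bin has at most $W^{O(1)}$ pieces. If it has more than one, store their first keys in a B-tree when $B\ge w$, and in a fusion node when $B<w$. Either structure answers predecessor queries in $O(1)$ I/Os and is built with $O(1)$ I/Os per piece. There are $O(n/M)$ pieces in such bins. Finally, one scan writes an array, indexed by $g$, that points to the bins. All of this takes $O(n/B)$ I/Os and blocks.

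\paragraph{Performing a lookup.}
Each round is described by $O(1)$ words, so $g$ is described by $O(\log\log n)=O(B)$ words. A lookup checks the backyard, reads the description of $g$, finds its bin, finds its piece by a predecessor query, and searches that piece. Each step takes $O(1)$ I/Os. This proves Theorem~\ref{thm:io}.

\end{document}
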